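# The simple cubic Ising model in a film: the Fisher–de Gennes law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical Casimir force per area in a three-dimensional Ising film of thickness $L$ is of exact order $L^{-3}$, as predicted by Fisher and de Gennes in 1978. The result covers every pair of plus, minus and free walls, as well as periodic films. The force is attractive for like walls and for periodic films, and repulsive for unlike walls. Above the critical temperature it lies between two functions of the finite-size scaling form $L^{-3}\Theta(L/\xi)$, each with exponential $\Theta$. Starting from two recent estimates on the critical bulk, we first show that a wired annulus of the FK–Ising model on $\mathbb Z^3$ is blocked with probability bounded below at all scales. We also separate the free energy of an open box into bulk, surface and edge terms, with an at most logarithmic remainder.

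## I. Introduction

The finite-size behavior of the square lattice Ising model is known in great detail. Exact solutions exist for strips [1] and for the open rectangle [2,3], whose partition function Hucht reduced to a Hankel determinant [4]. One purpose of these solutions is to compute the critical Casimir force, which the fluctuations of a nearly critical medium exert on its walls.

Fisher and de Gennes [5] predicted that in $d$ dimensions this force decays as $L^{-d}$ at the critical point. Nearby it should take the form $L^{-d}\Theta(L/\xi)$, where $\xi$ is the bulk correlation length; see also Privman and Fisher [6]. The prediction is a hyperscaling statement and is expected to fail for $d>4$. In $d=3$ it underlies the experiments on binary liquids [7] and is well supported by simulations [8], but the exact results are confined to low dimensions and to Gaussian, spherical and mean-field models [9]. Reflection positivity gives the sign of the force between mirror images [10]. To our knowledge, its order of magnitude has not been established for the three-dimensional Ising model with any boundary condition.

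There has recently been decisive progress on the critical bulk in $d=3$. Huang [11], and also Chang, Liu, Ma and Xu [12], bounded the bubble diagram. Li, Mei and Xia [13] then showed that a plus boundary induces a magnetization no larger than the natural fluctuation. They also showed that it raises the probability of a distant event by at most a constant factor. That comparison is one-sided. It does not bound the cost of opposing boundaries, and it gives no lower bound on the interaction of two walls.

In this work we derive the Fisher–de Gennes law by (i) improving this comparison to a two-sided estimate with a constant close to one, (ii) showing that every wall, including a free one, is felt at macroscopic distance, (iii) expressing Casimir potentials through densities of spin laws, and (iv) passing from the potential to the force by convexity.

### A. The model

Consider the film $\{1,\dots,M\}^2\times\{1,\dots,L\}$ with open sides. The walls are labelled by $a,b\in\{+,-,\mathrm o\}$, with numerical values $1,-1,0$, and

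$$Z^{ab}_{M,L}=\sum_\sigma\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y+a\beta\sum_{x_3=1}\sigma_x+b\beta\sum_{x_3=L}\sigma_x\Big).\tag{1.1}$$

In the periodic film, labelled $\mathrm p$, layer $L$ is coupled to layer $1$ instead. For each boundary condition, the reduced free energy per area, the bulk free energy and the Casimir force are

$$F_L=-\lim_{M\to\infty}M^{-2}\log Z_{M,L},\qquad f=\lim_{L\to\infty}F_L/L,\qquad \mathcal F_L=f+F_L-F_{L+1}.\tag{1.2}$$

A positive force is repulsive. We put $\varsigma=-1$ for $a=b$ and for $\mathrm p$, and $\varsigma=+1$ for $a\ne b$.

Throughout, $\beta_c/2\le\beta\le\beta_c$. The constants $c,C,\alpha>0$ depend neither on $\beta$ nor on any length, and $c,C$ may change from line to line. Let $\mu$ be the free state on $\mathbb Z^3$, and put

$$G(x,y)=\mu(\sigma_x\sigma_y),\qquad g(n)=G(0,ne_1),\qquad 1/\xi=-\lim_{n\to\infty} n^{-1}\log g(n).$$

Thus $\xi=\infty$ at $\beta_c$. Our main result is the following.

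**Theorem 1.** *There are surface free energies $f_a$ such that the Casimir potentials*

$$V_L^{ab}=F_L^{ab}-Lf-f_a-f_b,\qquad V_L^{\mathrm p}=F_L^{\mathrm p}-Lf$$

*and the Casimir forces satisfy, for each of these boundary conditions and all $L\ge2$,*

$$c\,L^{-2}e^{-CL/\xi}\le\varsigma V_L\le C\,L^{-2}e^{-cL/\xi},\tag{1.3}$$

$$c\,L^{-3}e^{-CL/\xi}\le\varsigma\mathcal F_L\le C\,L^{-3}e^{-cL/\xi}.\tag{1.4}$$

*In particular, $cL^{-3}\le\varsigma\mathcal F_L\le CL^{-3}$ at the critical point.*

The crossing estimate behind it is Theorem 2 in Section II. The box and the torus are treated in Theorem 3 in Section III F.

### B. Starting point

Let $|x|$ be the maximum norm, $\Lambda_r(x)=\{z:|z-x|\le r\}$ and $S_r(x)=\{z:|z-x|=r\}$. We omit the center if it is $0$. The event that all spins in $A$ are plus is denoted $A^+$, and

$$\pi(r)=\mu(\sigma_0\mid S_r^+).$$

We write $G_D$ for the two-point function in $D\subset\mathbb Z^3$ with free boundary.

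We use the Griffiths, FKG and GHS inequalities, the FK representation and its comparison of boundary conditions without further reference [14]. GHS implies

$$\mu(\sigma_x\mid A^+\cap B^+)\le\mu(\sigma_x\mid A^+)+\mu(\sigma_x\mid B^+).\tag{1.5}$$

The function $g$ is nonincreasing and log-convex [15, Sec. 5], and

$$g(\|x\|_1)\le G(0,x)\le g(|x|),\qquad g(n+1)\ge c\,g(n),\qquad g(2r)\le\pi(r)^2.\tag{1.6}$$

The first bounds are due to Messager and Miracle-Solé [16]. The other two follow from Griffiths' inequalities; the last is Tasaki's observation [17].

Let $\theta$ be the reflection in an axial or diagonal plane $\Pi$ of lattice sites, and let $D=\theta D$. The two sides are independent given $\sigma_\Pi$, so

$$G_D(x,\theta x)=\mu_D\big[\mu_D(\sigma_x\mid\sigma_\Pi)^2\big].\tag{1.7}$$

We also need the inequality of Ding, Song and Sun [18, Cor. 1.3]. For a finite ferromagnet and an external field $h$ of arbitrary signs,

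$$\operatorname{Cov}_h(\sigma_x,\sigma_y)\le\langle\sigma_x\sigma_y\rangle_{h=0}.\tag{1.8}$$

The two recent inputs are as follows. **At $\beta=\beta_c$, for all $r\ge1$,**

$$\sum_{x\in\Lambda_r}G(0,x)^2\le Cr^3g(r)^2,\qquad \pi(r)^2\le Cg(r).\tag{1.9}$$

The first bound is from [11, Thm. 5.1] and [12, Thm. 2.11]. We take it in the form recorded as (UB) in [13], which is our source for the content of those two papers. The second is its consequence [13, Prop. 1.3].

It follows that, at $\beta_c$,

$$c\,(r/R)^{3/2}\le g(R)/g(r)\le C\,r/R\qquad(1\le r\le R).\tag{1.10}$$

For the lower bound, restrict the sum over $\Lambda_R$ in (1.9) to $\|x\|_1\le r$. For the upper bound, put $\chi_r=\sum_{x\in\Lambda_r}G(0,x)$. The sliding-scale infrared bound [15, Thm. 5.6] states that $\chi_R/R^2\le C\chi_r/r^2$. Moreover, $\chi_R\ge cR^3g(R)$ by (1.6), and $\chi_r\le Cr^3g(r)$ by (1.9) and Cauchy–Schwarz.

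Finally, we introduce the smoothed spin

$$\hat\sigma_x^{\,r}=\mu(\sigma_x\mid\sigma_{S_r(x)})/\pi(r)\in[-1,1].\tag{1.11}$$

By the Markov property, a product of smoothed spins belonging to disjoint cubes has the expectation of the corresponding product of spins, divided by the factors $\pi(r)$.

## II. Screening

### A. Two frozen sets

Let $A,B$ be disjoint vertex sets of a finite graph carrying the zero-field Ising measure. Let $\mathcal K(\tau,\eta)$ be the probability that $\sigma_A=\tau$ and $\sigma_B=\eta$, and put

$$q=q(A,B)=\mathcal K(+,-)/\mathcal K(+,+).$$

In the FK measure with $A\cup B$ wired, $q$ is the probability that no open path joins $A$ to $B$. It increases when edges are removed or $\beta$ is lowered. This single number controls all dependence between the two sets.

**Lemma 1.** *For nonnegative nonzero vectors $u,u',w,w'$,*

$$q^4\le\frac{\langle u,\mathcal Kw\rangle\langle u',\mathcal Kw'\rangle}{\langle u,\mathcal Kw'\rangle\langle u',\mathcal Kw\rangle}\le q^{-4}.\tag{2.1}$$

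*In particular, conditioning on $\sigma_A$ changes the law of $\sigma_B$ by a density in $[q^4,q^{-4}]$.*

*Proof.* Put

$$\Xi(\tau,\eta)=\frac{\mathcal K(\tau,\eta)\mathcal K(-,-)}{\mathcal K(\tau,-)\mathcal K(-,\eta)}.$$

Up to a factor depending only on $\eta$, the ratio $\mathcal K(\tau,\eta)/\mathcal K(\tau,-)$ is the expectation of the increasing function

$$\exp\Big(\beta\sum_{x\notin B,\;y\in B,\;x\sim y}\sigma_x(\eta_y+1)\Big)$$

given $\sigma_A=\tau$ and $\sigma_B=-$. By FKG, $\Xi$ increases in $\tau$, and likewise in $\eta$. Hence $1\le\Xi\le\Xi(+,+)=q^{-2}$. So $\mathcal K$ is a product kernel times a function with values in $[1,q^{-2}]$, which gives (2.1). ∎

For an annulus we write

$$\kappa(\ell,R)=q(\Lambda_\ell,S_R),\qquad \bar\kappa=1-\kappa.$$

In any subgraph of $\mathbb Z^3$, and given any state of the edges outside the annulus, a crossing has probability at most $\bar\kappa(\ell,R)$. Consequently, for $\ell<t<R$,

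$$\bar\kappa(\ell,R)\le\bar\kappa(\ell,t)\,\bar\kappa(t,R),\qquad \pi(R)\le\pi(\ell)\,\bar\kappa(\ell,R).\tag{2.2}$$

**Lemma 2.** *In a subgraph of $\mathbb Z^3$, suppose that every path from $A$ to $B$ meets one of $N$ cubes $\Lambda_\ell(z_i)$, whose centers have distance at least $R>\ell$ from $A\cup B$. Then $q(A,B)\ge\kappa(\ell,R)^N$.*

*Proof.* If none of the $N$ annuli is crossed, then $A$ is not joined to $B$. These are decreasing events, each of probability at least $\kappa(\ell,R)$, and FKG applies. ∎

The aim of this section is a three-dimensional counterpart of the planar estimates in [19].

**Theorem 2.** *For all integers $1\le\ell\le3R/4$,*

$$\kappa(\ell,R)\ge c,\qquad \bar\kappa(\ell,R)\le C(\ell/R)^\alpha e^{-cR/\xi}.\tag{2.3}$$

*Moreover, $\bar\kappa(\ell,4\ell)\ge c$ for $\ell\le c\,\xi$.*

### B. Cancelling the magnetization on a surface

For a zero-field Ising measure $\mu$, put

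$$\rho=\frac{\mu(A^+\cap B^+)}{\mu(A^+)\mu(B^+)},\qquad\mu^{++}=\mu(\,\cdot\mid A^+\cap B^+).$$

By Griffiths' inequality, the events that $A$ and $B$ are each monochromatic are positively correlated. This reads $\rho(1+q)\ge2$, so

$$1-q\le2(1-1/\rho)\le2\log\rho.\tag{2.4}$$

An upper bound on $\rho$ therefore gives a lower bound on $q$, provided that $\rho$ is close to one.

The next lemma is in substance [13, Prop. 3.1]. The ideas of varying the couplings at fixed spin means and of cancelling the magnetization patch by patch come from there; see also [12]. We give a proof because we need to choose the surface freely.

**Lemma 3.** *In a finite graph, let $\Pi$ be disjoint from $A\cup B$ and meet every path from $A$ to $B$. Let $\Pi$ be partitioned into $N$ patches. Suppose that $\mu^{++}(\sigma_x)\le u$ and $\mu^{++}(\sigma_x\sigma_y)\ge\gamma\ge5u^2$ whenever $x,y$ lie in the same patch, where $\gamma>0$. Then $\log\rho\le5Nu^2/\gamma$.*

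*Proof.* The function $\mu^{++}(e^{-k\cdot\sigma})$ tends to infinity with $k\in[0,\infty)^\Pi$. Let $k$ be a minimizer and $e^{-I}$ the minimum. Let $\nu\propto e^{-k\cdot\sigma}\mu^{++}$, with means $m_x=\nu(\sigma_x)$. Minimality gives $m_x\le0$ and $k_xm_x=0$ on $\Pi$. The relative entropy of $\nu$ with respect to $\mu$ is therefore $I-\log\mu(A^+\cap B^+)$.

We first show that $\log\rho\le I$. For ferromagnetic couplings $J$ define

$$\Gamma_J(m)=\sup_h\big[h\cdot m-\log\mu_J(e^{h\cdot\sigma})\big].$$

By the Gibbs variational principle,

$$\Gamma_\beta(m)\le I-\log\mu(A^+\cap B^+).$$

If all $|m_x|<1$, the supremum is attained at the unique field $h$ producing the means $m$. Then (1.8) gives

$$\frac{\partial\Gamma_J(m)}{\partial J_{xy}}=\mu_J(\sigma_x\sigma_y)-\operatorname{Cov}_{J,h}(\sigma_x,\sigma_y)-m_xm_y\ge-m_xm_y.$$

Deleting all edges with $m_xm_y\le0$ therefore does not increase $\Gamma$. This extends to our $m$ by considering $(1-\varepsilon)m$, because $\Gamma$ is convex, is lower semicontinuous and vanishes at $0$.

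Let $J'$ be the remaining couplings. Since $m=1$ on $A\cup B$ and $m\le0$ on $\Pi$, they do not connect $A$ to $B$. Sending $h$ to infinity on $A\cup B$ and using Griffiths' inequality, we get

$$\Gamma_\beta(m)\ge\Gamma_{J'}(m)\ge-\log\big[\mu_{J'}(A^+)\mu_{J'}(B^+)\big]\ge-\log\big[\mu(A^+)\mu(B^+)\big].$$

Thus $\log\rho\le I$.

It remains to bound $I$. By FKG, $\mu^{++}(e^{-k\cdot\sigma})$ is at least the product of the corresponding expectations over the patches. So it suffices to show that

$$\psi(t):=\log\mu^{++}(e^{-tX})\ge-5u^2/\gamma\qquad(t\ge0)$$

for every convex combination $X$ of the spins in one patch.

Such an $X$ has mean $\bar X\in[0,u]$ and variance $v\ge4\gamma/5$. Its third cumulant is nonpositive by GHS. Jensen's inequality and $e^s\ge1+s+s^2/2+s^3/6$ give

$$\psi(t)\ge-t\bar X,\qquad\psi(t)\ge-t\bar X+\log(1+t^2v/2).$$

If $\bar X=0$ we are done. Otherwise put $t_0=4\bar X/v$ and $y=t_0\bar X\le5u^2/\gamma\le1$. Then $\psi(t_0)\ge-y+\log(1+2y)\ge0$. By convexity, $\psi\ge0$ beyond $t_0$, while $\psi\ge-y$ on $[0,t_0]$. ∎

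Apply the lemma in a large box to $A=\Lambda_\ell$, $B=S_R$ and $\Pi=S_t$, and let the box grow. Use patches of diameter at most $s\le2t$, on which $\mu^{++}(\sigma_x\sigma_y)\ge G(x,y)\ge g(3s)$. If $u$ bounds $\mu^{++}(\sigma_x)$ on $S_t$, we obtain

$$5u^2\le g(3s)\quad\Longrightarrow\quad\log\rho(\ell,R)\le C\,(t/s)^2\,u^2/g(3s).\tag{2.5}$$

For $t=2\ell$ and $R=4\ell$ one may take $u=\pi(\ell)$.

### C. The critical annulus

To make (2.5) small, we need a sphere on which the inner cube induces little magnetization. Such a sphere exists because the cube has a bounded total influence, which must be shared among many scales.

**Lemma 4.** *At $\beta_c$, $\bar\kappa(\ell,2\cdot64^n\ell)\le C/n$ for all $\ell,n\ge1$.*

*Proof.* Let $A=\Lambda_\ell$. By (1.9) and (1.10), $\pi(\ell)^2\le C(s/\ell)\,g(3s)$ for $3s\le\ell$. So (2.5) applies with $t=2\ell$ and $s$ a small fixed fraction of $\ell$. It gives $\rho(\ell,4\ell)\le C$ for large $\ell$, and hence for all $\ell$.

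The conditional probability of $A^+$ given the spins in $\{|z|\ge4\ell\}$ is largest when they are all plus. Therefore

$$\mu(Y\mid A^+)\le C\mu(Y)\tag{2.6}$$

for every nonnegative function $Y$ of these spins.

For $j=1,\dots,n$, put $t_j=8^j\ell$. Let $u_j$ be the maximum of $\mu(\sigma_x\mid A^+)$ on $S_{t_j}$, attained at $x_j$, and put $Y_j=\hat\sigma_{x_j}^{\,t_j/2}$. The cubes of these smoothed spins are disjoint and lie in $\{|z|\ge4\ell\}$. For $i<j$, (1.6) and (1.10) give

$$\mu(Y_iY_j)\le\frac{g(t_j/2)}{\sqrt{g(t_i)g(t_j)}}\le C\,8^{-(j-i)/2}.$$

Since $|Y_j|\le1$, it follows that $\mu[(\sum_jY_j)^2]\le Cn$. By (2.6),

$$\sum_{j=1}^n\frac{u_j}{\pi(t_j/2)}=\mu\Big(\sum_jY_j\,\Big|\,A^+\Big)\le C\mu\Big(\Big|\sum_jY_j\Big|\Big)\le C\sqrt n.$$

Using (1.9) and (1.10) again, we find an index $j$ with $u_j^2\le Cg(t_j)/n$.

Now let $R=2\cdot64^n\ell$. By (1.5), the magnetization under $\mu^{++}$ on $S_{t_j}$ is at most $u=u_j+\pi(R/2)$, and $\pi(R/2)^2\le C8^{-n}g(t_j)$. Hence $u^2\le Cg(6t_j)/n$. For large $n$, (2.5) applies with $t=t_j$ and $s=2t_j$, and gives $\log\rho(\ell,R)\le C/n$. The claim follows from (2.4). ∎

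By (2.2) and monotonicity in $\beta$, we conclude that

$$\bar\kappa(\ell,R)\le C(\ell/R)^\alpha\qquad(\beta\le\beta_c).\tag{2.7}$$

For $\ell\le3R/4$, cover the sphere of radius $\lfloor7R/8\rfloor$ by a bounded number of cubes whose radius is a small fixed fraction of $R$. Lemma 2 and (2.7) then give $\kappa(\ell,R)\ge c$ for large $R$. For bounded $R$ this is trivial. This proves the first bound in (2.3).

### D. The correlation length

We first extend the second bound of (1.9) to all our temperatures:

$$g(2r)\le\pi(r)^2\le Cg(r)\qquad(r\ge1).\tag{2.8}$$

Only large $r$ needs an argument. Let $A$ be the face $\{z\in S_r:z_1=r\}$. By (1.5), $\pi(r)\le6\mu(\sigma_0\mid A^+)$.

Work in a large box that is symmetric about the plane $\Pi=\{z_1=\lfloor r/2\rfloor\}$. Cover the points at distance $\lfloor r/4\rfloor$ from $A$ by a bounded number of cubes. Lemma 2 gives $q(A,\Pi)\ge c$, so by Lemma 1 conditioning on $A^+$ changes the law of $\sigma_\Pi$ by a bounded density. Cauchy–Schwarz and (1.7) now give

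$$\mu(\sigma_0\mid A^+)^2\le Cg(2\lfloor r/2\rfloor)\le Cg(r),$$

which proves (2.8).

Following Kesten [20], we define a length by a crossing criterion:

$$\ell_*=\inf\{r\ge1:\bar\kappa(r,4r)\le\varepsilon_0\}\in[1,\infty],$$

where $\varepsilon_0$ is a small absolute constant.

**Lemma 5.** *We have $c\,\xi\le\ell_*\le C\xi$, and*

$$g(n)\ge e^{-Cn/r}g(r)\qquad(1\le r\le\ell_*,\ n\ge0).\tag{2.9}$$

*If $\ell_*<\infty$, then $\bar\kappa(\ell_*,R)\le Ce^{-cR/\ell_*}$ for $R>\ell_*$.*

*Proof.* The last claim is a Peierls estimate. Put $r=\ell_*$, and call $z\in r\mathbb Z^3$ bad if $\Lambda_r(z)$ is joined to $S_{4r}(z)$. A crossing from $\Lambda_r$ to $S_R$ produces a self-avoiding chain of $k\ge R/r-C$ bad points in $\{5r\le|z|\le R-4r\}$. The chain starts on $S_{5r}$, and consecutive points have distance $r$.

There are at most $C26^k$ such chains. Each contains at least $k/17^3$ points at mutual distance greater than $8r$, and these are all bad with probability at most $\varepsilon_0^{k/17^3}$. For small $\varepsilon_0$ this gives the claim. Since $g(R)\le\bar\kappa(\ell_*,R)$, it also gives $\xi\le C\ell_*$.

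Next let $6\le r<\ell_*$ and $s=\lfloor r/6\rfloor$. Either $5\pi(r)^2>g(3s)$, or (2.4) and (2.5) give

$$\varepsilon_0<\bar\kappa(r,4r)\le C\pi(r)^2/g(3s).$$

In both cases $g(3s)\le C\pi(r)^2\le Cg(r)$. As $3s\le r/2$, log-convexity yields $g(n+1)/g(n)\ge e^{-C/r}$ for $n\ge r$. This proves (2.9) for these $r$. The case $r=\ell_*$ follows from the case $r-1$, and bounded $r$ is covered by (1.6). Finally, (2.9) implies $\xi\ge c\,\ell_*$. ∎

To finish the proof of Theorem 2, let $\ell\le3R/4$ and let $R$ exceed a large multiple of $\ell_*$. Cover the sphere of radius $\lfloor7R/8\rfloor$ by $C(R/\ell_*)^2$ cubes of radius $\ell_*$. Lemmas 2 and 5 give

$$\bar\kappa(\ell,R)\le C(R/\ell_*)^2\,\bar\kappa(\ell_*,\lfloor R/10\rfloor)\le Ce^{-cR/\xi}.$$

The final bound is trivial for smaller $R$. Its geometric mean with (2.7) is the second bound in (2.3), with $\alpha$ halved. The last assertion of the theorem follows from the definition of $\ell_*$. ∎

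## III. Results

### A. Transfer matrix and convexity

Fix $M$, and let $E(\tau)=\beta\sum_{x\sim y}\tau_x\tau_y$ be the interaction within a layer. Put

$$T(\tau,\eta)=e^{E(\tau)/2+\beta\tau\cdot\eta+E(\eta)/2},\qquad v_a(\tau)=e^{E(\tau)/2+a\beta\sum_x\tau_x}.$$

The matrix $T$ is positive definite. Let $\lambda$ be its largest eigenvalue and $\Omega$ the positive normalized eigenvector. We have $Z^{ab}_{M,L}=\langle v_a,T^{L-1}v_b\rangle$ and $Z^{\mathrm p}_{M,L}=\operatorname{tr}T^L$. Define

$$\mathcal R^{ab}_L=\frac{\langle v_a,T^{L-1}v_b\rangle}{\lambda^{L-1}\langle v_a,\Omega\rangle\langle\Omega,v_b\rangle},\qquad\mathcal R^{\mathrm p}_L=\frac{\operatorname{tr}T^L}{\lambda^L},\qquad V_{M,L}=-M^{-2}\log\mathcal R_L.\tag{3.1}$$

By spin reversal, it suffices to treat $++$, $\mathrm{oo}$, $\mathrm p$, $+\mathrm o$ and $+-$.

**Lemma 6.** *The function $L\mapsto\varsigma V_{M,L}$ is convex, nonincreasing and nonnegative.*

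*Proof.* Since $V_{M,L}\to0$ as $L\to\infty$, only convexity has to be shown. For like walls and for $\mathrm p$, $Z_{M,L}$ is a positive combination of $L$th powers of positive numbers, hence log-convex.

For $b\in\{\mathrm o,-\}$, the ratio $Z^{+b}_{M,L}/Z^{+b}_{M,L+1}$ is a constant times the probability that the first layer is all plus in the film of thickness $L+1$. This probability increases with $L$, by Griffiths' inequality for $b=\mathrm o$ and by FKG for $b=-$. So $Z^{+b}_{M,L}$ is log-concave. ∎

### B. The upper bound

Let $q_L$ be the quantity $q$ for the first and last layers of the free film. Up to factors depending on one layer only, the corresponding kernel $\mathcal K$ is $T^{L-1}$. Lemma 1 with $u'=w'=\Omega$ gives

$$q_L^4\le\mathcal R_L^{ab}\le q_L^{-4},\qquad T^L(\tau,\tau)\le q_{L+1}^{-4}\lambda^L\Omega(\tau)^2.$$

Summing the second bound over $\tau$ gives $1\le\mathcal R_L^{\mathrm p}\le q_{L+1}^{-4}$.

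For $L\ge8$, cover the middle layer by $C(1+M/L)^2$ cubes of radius $\lfloor L/8\rfloor$, and apply Lemma 2 with $R=\lfloor L/4\rfloor$. Theorem 2 yields

$$|\log\mathcal R_L|\le C(1+M/L)^2e^{-cL/\xi}.\tag{3.2}$$

For $2\le L<8$ the same bound follows from $q_L\ge e^{-2\beta M^2}$.

Put $f_{a,M}=M^{-2}(\tfrac12\log\lambda-\log\langle v_a,\Omega\rangle)$. Then

$$-M^{-2}\log Z^{ab}_{M,L}=-LM^{-2}\log\lambda+f_{a,M}+f_{b,M}+V^{ab}_{M,L}.$$

As $M\to\infty$, the left side tends to $F_L^{ab}$, and $-M^{-2}\log\lambda$ tends to $f$. Taking $a=b$, we see from (3.2) that the upper and lower limits of $f_{a,M}$ differ by at most $CL^{-2}$ for every $L$. Hence $f_a=\lim_Mf_{a,M}$ exists, and $V_{M,L}\to V_L$ for each boundary condition. This proves the upper bound in (1.3).

### C. Every wall is felt at macroscopic distance

Let $H=\{z_3\ge1\}$. The next lemma says that a free wall lowers distant correlations by a definite fraction. The reason is that two points may be connected only by a detour through the removed half-space.

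**Lemma 7.** *For every $L\ge2$ there are integers $r,h,n$ with $L+1\le h-r$ and $L\le n\le CL$, and points $x,y$ at height $h$, with the following properties. The cubes $\Lambda_r(x)$ and $\Lambda_r(y)$ are disjoint and lie in $\Lambda_{3n}(x)$. With $\delta=ce^{-CL/\xi}\le1$,*

$$G(x,y)-G_H(x,y)\ge\delta\pi(r)^2,\qquad g(2h)\ge\delta\pi(r)^2.\tag{3.3}$$

*Proof.* Let $K_0$ be the constant of Lemma 8 in the Appendix, and put $r=\min(L,\ell_*)$. Let $n$ be the smallest number of the form $(2^j+2)r$ that is at least $10(K_0+4)L$. Then $n\le CL$ and $n/r\le C(1+L/\xi)$. Put

$$h=\lfloor n/2\rfloor,\qquad x=(0,0,h),\qquad y=(2n-4r,0,h).$$

The second bound in (3.3) follows from (2.8) and (2.9).

Lemma 8, translated vertically by $h-n$, provides a U-shaped tube $U$ with

$$G_U(x,y)\ge e^{-Cn/r}g(r).$$

The horizontal part of $U$ lies outside $H$. Within $H$, one vertical part lies in $\{|z-x|<n\}$ and the other in $\{|z-x|>3n/2\}$. Thus $U$ is disjoint from

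$$\mathcal A=H\cap\{n\le|z-x|\le3n/2\}.$$

Let $\phi$ be the free FK measure on $\mathbb Z^3$. Let $\mathcal B$ be the event that no open path in $\mathcal A$ joins $S_n(x)$ to $S_{\lfloor3n/2\rfloor}(x)$. By Theorem 2, $\phi(\mathcal B)\ge c$. On $\mathcal B$, the points $x,y$ are not joined inside $H$. Given $\mathcal B$, the configuration in $U$ dominates the free FK measure of $U$. Therefore

$$G(x,y)\ge\phi(x\leftrightarrow y\text{ in }H)+\phi(\mathcal B,\ x\leftrightarrow y\text{ in }U)\ge G_H(x,y)+c\,G_U(x,y).$$

Together with (2.8), this gives the first bound in (3.3). ∎

### D. The lower bound

Let $\mu_M$ be the Ising measure on the infinite cylinder $\{1,\dots,M\}^2\times\mathbb Z$. Its layers form a reversible Markov chain with stationary law $\Omega^2$. Let $\mu_M^a$ be the measure on the half-cylinder $z_3\ge1$ with wall $a$. On the layers of height at least $k$, its density with respect to $\mu_M$ depends only on layer $k$ and equals

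$$p_k^a(\tau)=\frac{(T^{k-1}v_a)(\tau)}{\lambda^{k-1}\langle v_a,\Omega\rangle\,\Omega(\tau)}.$$

Since $v_+$ is proportional to the all-plus column of $T$, (3.1) gives

$$\mathcal R^{aa}_{2k-1}=\mu_M[(p_k^a)^2],\qquad\mathcal R^{+b}_{k-1}=p_k^b(+).\tag{3.4}$$

By FKG, $p_k^-(+)\le p_k^{\mathrm o}(+)$. Hence $V^{+-}_{M,L}\ge V^{+\mathrm o}_{M,L}$, and the case $+-$ reduces to $+\mathrm o$.

We claim that

$$p_k^{\mathrm o}(\tau)\ge p_k^{\mathrm o}(+)\qquad\text{for all }\tau.\tag{3.5}$$

Consider $j$ layers with a free wall, followed by a frozen layer. Up to a factor independent of $j$, the ratio $(T^jv_{\mathrm o})(\tau)/(T^jv_{\mathrm o})(+)$ is an FK probability with the frozen layer wired. It is the probability that no open path joins frozen sites at which $\tau$ has different signs. This decreases in $j$, and the ratio tends to $\Omega(\tau)/\Omega(+)$. That proves (3.5).

For the periodic case, let $\mu_M^\otimes$ be the product of the marginals of $\mu_M$ on $\{z_3\ge k\}$ and on $\{z_3\le-k\}$. On these layers, the density of $\mu_M$ with respect to $\mu_M^\otimes$ is

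$$\frac{T^{2k}(\tau,\eta)}{\lambda^{2k}\Omega(\tau)\Omega(\eta)},$$

where $\tau,\eta$ are the layers $\pm k$. Its second moment is $\mathcal R^{\mathrm p}_{4k}$.

Now fix $L$, take $r,h,n,x,y,\delta$ from Lemma 7, and put $k=h-r$. Write $\hat\sigma=\hat\sigma^{\,r}$, and let $\theta$ be the reflection in layer $0$. In each case we choose two measures and an observable $Y$ with $|Y|\le1$:

| Walls | $\nu$ | $\nu'$ | $Y$ | Upper bound on $\nu[(d\nu'/d\nu)^2]$ |
|---|---|---|---|---|
| $++$ | $\mu_M$ | $\mu_M^+$ | $\hat\sigma_x$ | $\mathcal R^{++}_{2k-1}$ |
| $\mathrm{oo}$ | $\mu_M$ | $\mu_M^{\mathrm o}$ | $-\hat\sigma_x\hat\sigma_y$ | $\mathcal R^{\mathrm{oo}}_{2k-1}$ |
| $+\mathrm o$ | $\mu_M^{\mathrm o}$ | $\mu_M$ | $\hat\sigma_x\hat\sigma_y$ | $1/\mathcal R^{+\mathrm o}_{k-1}$ |
| $\mathrm p$ | $\mu_M^\otimes$ | $\mu_M$ | $\hat\sigma_x\hat\sigma_{\theta x}$ | $\mathcal R^{\mathrm p}_{4k}$ |

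The densities refer to the layers $z_3\ge k$, or $|z_3|\ge k$ in the last row. The third row uses (3.5). All four thicknesses are at least $L$, so by Lemma 6 each entry in the last column is at most $\exp(M^2\varsigma V_{M,L})$.

By Theorem 2, we can choose $R=Kn$, with $K$ a large constant, such that

$$\kappa(3n,R)^{-4}\le1+\delta/4.$$

Take horizontal translates $Y_1,\dots,Y_N$ of $Y$ along a square grid of spacing $2R+2$, staying at distance $\sqrt M$ from the sides. For large $M$ we have $N\ge cM^2/L^2$ and

$$\nu'(Y_i)-\nu(Y_i)\ge\delta/2.\tag{3.6}$$

Indeed, two-point functions converge monotonically to $G$ or $G_H$ as the distance from the sides grows, so (3.3) applies. In the first row we also use $\mu_M^+(\sigma_x)^2\ge\mu_M(\sigma_x\sigma_{\theta x})$, which follows by freezing layer $0$ to plus.

Under $\nu$ the $Y_i$ are almost independent. In the first three rows, $\nu$ is a zero-field measure on a subgraph of $\mathbb Z^3$. By Lemma 1, conditioning on the spins at distance at least $R$ from the $i$th translate of $x$ changes the mean of $Y_i$ by at most $\delta/4$. These spins determine all the other $Y_j$. In the last row, the same holds after conditioning on the lower half, given which every $Y_i$ has mean zero.

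Put $X=\sum_iY_i$. Applying Hoeffding's lemma to one variable at a time gives, for $t>0$,

$$\log\nu(e^{tX})\le t\nu(X)+N(t\delta/4+t^2/2).$$

On the other hand, Jensen's inequality and Cauchy–Schwarz give

$$e^{t\nu'(X)}\le\nu'(e^{tX/2})^2\le\nu[(d\nu'/d\nu)^2]\;\nu(e^{tX}).$$

With $t=\delta/4$ and (3.6), we obtain

$$M^2\varsigma V_{M,L}\ge N\delta^2/32\ge cM^2L^{-2}e^{-CL/\xi}.$$

Letting $M\to\infty$ completes the proof of (1.3).

### E. From the potential to the force

Put $W_L=\varsigma V_L$. By Lemma 6, the differences $\varsigma\mathcal F_L=W_L-W_{L+1}$ are nonnegative and nonincreasing. For $L\ge3$ this gives

$$\varsigma\mathcal F_L\le2W_{\lceil L/2\rceil}/L,$$

while $\varsigma\mathcal F_2\le W_2$. The upper bound in (1.4) follows.

For every integer $K\ge2$ we also have

$$\varsigma\mathcal F_L\ge\frac{W_L-W_{KL}}{KL}.$$

By (1.3), a sufficiently large constant $K$ gives $W_{KL}\le W_L/2$ for all $L$ and $\beta$. This proves the lower bound in (1.4), and with it Theorem 1. ∎

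### F. The box and the torus

We now turn to the three-dimensional analogue of the open rectangle. The following expansion is predicted by finite-size scaling [6,21], where the logarithm is attributed to the corners.

**Theorem 3.** *There are constants $f_s,f_e$, depending only on $\beta$, such that for every $K\ge1$ and all $4\le L\le L_1,L_2,L_3\le KL$, the open box and the torus with these side lengths satisfy*

$$-\log Z^{\rm box}=fL_1L_2L_3+2f_s(L_1L_2+L_2L_3+L_3L_1)+4f_e(L_1+L_2+L_3)+O(\log L),$$

$$-\log Z^{\rm torus}=fL_1L_2L_3+O(1).$$

*The error bounds depend only on $K$.*

*Proof.* The proof of (3.2) applies equally to rectangular cross sections. It also applies to periodic ones if the annuli are taken smaller than the periods. Let $\Phi=-\log Z$, and let all side lengths lie in $[n,4Kn]$. By (3.1), in each variable separately, $\Phi$ is within $O(1)$ of an affine function for the box and of a linear function for the torus.

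For the box, let $I_i$ be affine interpolation in $L_i$ at the nodes $n$ and $2n$. Put $P_n=I_1I_2I_3\Phi$, a symmetric polynomial that is affine in each variable. The operators $I_i$ are uniformly bounded on $[n,4Kn]^3$, so there

$$\Phi-P_n=(1-I_1)\Phi+I_1(1-I_2)\Phi+I_1I_2(1-I_3)\Phi=O(1).$$

In particular, $P_{2n}-P_n$ is bounded on $\{2n,4n\}^3$, so its coefficients of degree $j$ are $O(n^{-j})$.

Along $n=2^k$, the coefficients of $P_n$ of degree $j\ge1$ therefore converge, with error $O(n^{-j})$. The constant term is $O(k)$. Choosing $n\le L<2n$ gives the expansion, and the leading coefficient is necessarily $f$.

For the torus, use linear interpolation at the single node $n$. Then $P_n$ is a multiple of $L_1L_2L_3$, and only the coefficient of degree three occurs. ∎

## IV. Discussion

We have shown that the critical Casimir force in a three-dimensional Ising film has the sign and the power of $L$ predicted by finite-size scaling. Above $T_c$, it is cut off exponentially on the scale of the bulk correlation length. The result does not require the existence of any critical exponent.

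The only inputs specific to the critical model in three dimensions are the two bounds (1.9). The second of them fails for $d>4$ [22], in agreement with the expected breakdown of the Fisher–de Gennes law there. The upper bound (3.2) uses only the positivity of the boundary vectors, so it also holds for patterned or random surface fields.

Two questions remain open. First, at $T_c$ we confine $\varsigma L^3\mathcal F_L$ to a compact subinterval of $(0,\infty)$, but we do not prove that it converges to a universal amplitude. That would presumably require uniqueness of the scaling limit. Second, we have not treated $T<T_c$, where opposing walls force an interface into the film and Theorem 2 fails at large scales.

## Appendix: Correlations in a bent tube

Call the set of sites within distance $K_0r$ of a union of segments its tube.

**Lemma 8.** *There is a constant $K_0$ with the following property. Let $1\le r\le\ell_*$ and $n=(2^j+2)r$ with $j\ge0$. Let $U$ be the tube of the three segments*

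$$\{0\}\times\{0\}\times[0,n],\qquad[-r,2n-3r]\times\{0\}\times\{r\},\qquad\{2n-4r\}\times\{0\}\times[0,n].$$

*Then $x=(0,0,n)$ and $y=(2n-4r,0,n)$ satisfy $G_U(x,y)\ge e^{-Cn/r}g(r)$.*

*Proof.* We start with a short straight tube and enlarge it by reflections.

Let $D=\Lambda_{K_0r}$ and $w=3re_3$. Freeze the boundary of $D$ to plus. As in [13, (A.3)], the Griffiths and GHS inequalities give

$$g(3r)\le G_D(0,w)+\pi\big((K_0-3)r\big)^2.$$

By (2.2), (2.7), (2.8) and (2.9), the last term is at most $g(3r)/2$ when $K_0$ is a large constant. Hence $G_D(0,w)\ge c\,g(r)$.

Now let $D$ be any finite domain. Suppose that the plane of a reflection $\theta$ separates two points $z,w\in D$, and that $|w-\theta w|\ge r$. Put $D'=D\cup\theta D$. Conditional independence, (1.7) and Cauchy–Schwarz give

$$G_D(z,w)^2\le G_{D'}(z,w)^2\le G_{D'}(z,\theta z)\,G_{D'}(w,\theta w).$$

Since $G_{D'}(w,\theta w)\le g(r)$, we obtain

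$$\frac{G_{D'}(z,\theta z)}{g(r)}\ge\Big(\frac{G_D(z,w)}{g(r)}\Big)^2.\tag{A.1}$$

Reflect the tube of a straight segment of length $s$ in the perpendicular plane that cuts the segment at distance $r$ from one end. The result is the tube of a segment of length $2s-2r$. Starting from $s=3r$ and applying (A.1) $j$ times, we find that the tube of the segment from $0$ to $x$ carries a correlation of at least $c^{2^j}g(r)$ between these two points.

Next apply (A.1) to the diagonal reflection

$$(z_1,z_2,z_3)\mapsto(z_3-r,\,z_2,\,z_1+r),$$

with $z=x$ and $w=0$. This links $x$ to $x'=(n-r,0,r)$. Finally, apply (A.1) to the reflection in the plane $z_1=n-2r$, with $z=x$ and $w=x'$. This links $x$ to $y$, and the resulting domain is $U$. Altogether,

$$G_U(x,y)\ge c^{2^{j+2}}g(r)\ge e^{-Cn/r}g(r).\qquad∎$$
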